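# Diophantine inheritance beyond exponents: the Khintchine–Groshev theorem on degenerate p-adic and real manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Datta and Ghosh proved that the Diophantine exponent of an affine subspace of $\mathbb Q_p^n$ is inherited by its nondegenerate submanifolds and by good nonplanar measures. We compute this exponent for every subspace and extend inheritance from exponents to approximating functions. Over both $\mathbb Q_p$ and $\mathbb R$, we prove that the divergence half of the Khintchine–Groshev theorem holds on every $C^1$ manifold of positive dimension, with no curvature or Diophantine hypothesis. We determine exactly which affine subspaces satisfy the convergence half, and show that this property is not always inherited.

## 1. Introduction

### 1.1 Notation

Let $K$ be $\mathbb Q_p$ or $\mathbb R$, with absolute value $|\cdot|$ and sup norm $\|\cdot\|$. For an integer vector $q$, let $H(q)$ be the largest ordinary absolute value of its coordinates. Put
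$$d=n+1,\qquad \sigma=\begin{cases}0,&K=\mathbb Q_p,\\ 1,&K=\mathbb R,\end{cases}\qquad w_0=d-\sigma .$$
Thus $\|q\|\le H(q)^\sigma$, and $w_0$ is the Dirichlet exponent. We write $\tilde y=(1,y)$.

An *approximating function* is a non-increasing $\psi:[1,\infty)\to(0,\infty)$. A point $y\in K^n$ is *$\psi$-approximable* if
$$|q\cdot\tilde y|<\psi(H(q))\quad\text{for infinitely many } q=(q_0,\dots,q_n)\in\mathbb Z^d .$$
The exponent $w(y)$ is the supremum of those $v$ for which $y$ is $h^{-v}$-approximable. Let
$$S(\psi)=\sum_{h\ge1}h^{w_0-1}\psi(h).$$
This series converges if and only if $\sum_t2^{tw_0}\psi(2^t)$ does. A manifold is *of Groshev type* if almost no point on it is $\psi$-approximable when $S(\psi)<\infty$, and almost every point is when $S(\psi)=\infty$.

After permuting coordinates, an $s$-dimensional affine subspace has the form $\mathcal L=\{(x,\tilde xA):x\in K^s\}$. Put $R=(I_{s+1}\ \,A)$, so that $q\cdot\tilde y=\tilde x\cdot Rq$ on $\mathcal L$. Let $w(A)$ be the supremum of those $v$ for which $\|Rq\|<H(q)^{-v}$ has infinitely many solutions. Every point of $\mathcal L$ is $\psi$-approximable if
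$$\liminf_{H(q)\to\infty}\frac{\|Rq\|}{\psi(H(q))}=0. \tag{1}$$

A $C^l$ submanifold is locally the graph of a $C^l$ map, after permuting coordinates. Over $\mathbb Q_p$, the class $C^l$ is defined by difference quotients, as in [KT]. A submanifold of $\mathcal L$ is *$l$-nondegenerate in $\mathcal L$* if, at almost every point, the derivatives of orders $1,\dots,l$ of a parametrization span the linear part of $\mathcal L$. The terms Federer, good and nonplanar are recalled in §4.

### 1.2 Previous results

**Exponents.** Let $\mu$ be Federer and let $(f,\mu)$ be good and nonplanar in $\mathcal L$. Kleinbock [K2] over $\mathbb R$, and Datta and Ghosh [DG] over $\mathbb Q_p$, proved that
$$w(f_*\mu)=w(\mathcal L)=\inf_{y\in\mathcal L}w(y)=\inf_{x\in\operatorname{supp}\mu}w(f(x)). \tag{2}$$
Here the first two terms are essential suprema of $w$. They expressed this number through higher exponents of $A$. They identified it as $\max(w_0,w(A))$ when all rows, or all columns, of $A$ are rational multiples of one of them. Over $\mathbb R$, Huang [Hu] proved that $w(\mathcal L)=n$ if and only if $w(A)\le n$. As reported in [Hu, §1.2], Simmons showed that the real higher exponents are redundant, and a similar argument appears in Shah–Yang [SY].

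**Groshev type.** Manifolds nondegenerate in the whole space are of Groshev type. This is due to [Be, BKM, BBKM] over $\mathbb R$, and to [MS] for analytic $p$-adic manifolds. For degenerate real manifolds, the known general results assume that $w(A)$ and the higher exponents are less than $n$. Under that assumption, Ghosh [G1] proved convergence for $\mathcal L$ and its nondegenerate submanifolds, and Beresnevich, Ganguly, Ghosh and Velani [BGGV] proved divergence for $\mathcal L$.

**Open questions.** Problem 5 of [BBKM] asks for criteria for a subspace to be of Groshev type for convergence or for divergence; see also [G2, §2]. Kleinbock [K1, §6] asked whether the convergence–divergence "dividing line" of a subspace is inherited by its nondegenerate submanifolds.

### 1.3 Results

When $h^{w_0}\psi(h)$ is bounded, put
$$\psi^*(h)=h^{-w_0}\sup_{k\ge h}k^{w_0}\psi(k).$$
So $\psi^*=\psi$ whenever $h^{w_0}\psi(h)$ is non-increasing. Call $\mathcal L$ *$(\psi,\tau)$-Diophantine* if
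$$\liminf_{H(q)\to\infty}\frac{\|Rq\|}{\psi^*\big(H(q)/(\log H(q))^\tau\big)}>0. \tag{3}$$
When $\psi=\psi^*$, this says that the obstruction (1) fails by a logarithmic margin.

**Theorem A (inheritance).** *Let $\mathcal L$ be $(\psi,\tau)$-Diophantine.*

(i) *Let $\mu$ be a Federer measure on a Besicovitch space $X$, and let $f:X\to\mathcal L$ be continuous, with $(f,\mu)$ $\alpha$-good and nonplanar in $\mathcal L$. If $\tau>d/(\alpha w_0)$ and $\psi(h)\ll (h(\log h)^\tau)^{-w_0}$, then $f(x)$ is $\psi$-approximable for $\mu$-almost no $x$.*

(ii) *Let $\mathcal M\subset\mathcal L$ be a $C^l$ submanifold of dimension $m\ge1$ that is $l$-nondegenerate in $\mathcal L$, where $l\ge2$. If $\tau\ge5m^3l^2$ and $S(\psi)<\infty$, then almost no point of $\mathcal M$ is $\psi$-approximable.*

**Theorem B (divergence always holds).** *Let $1\le m\le n$, let $U\subset K^m$ be open, and let $g:U\to K^{n-m}$ be locally Lipschitz. If $S(\psi)=\infty$, then $(x,g(x))$ is $\psi$-approximable for almost every $x\in U$. In particular, the divergence statement holds on every $C^1$ submanifold of positive dimension.*

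**Corollary C.**

(i) *Let $\mu$ be Federer and let $(f,\mu)$ be good and nonplanar in an arbitrary $\mathcal L$. Then, for $\mu$-almost every $x$,*
$$w(f(x))=\min_{y\in\mathcal L}w(y)=\max(w_0,w(A)).$$

(ii) *Let $\mathcal M$ and $\tau$ be as in Theorem A(ii). If $\|Rq\|\gg H(q)^{-w_0}(\log H(q))^{\tau w_0}$, and in particular if $w(A)<w_0$, then $\mathcal M$ is of Groshev type.*

Part (i) contains (2), the main theorem of [DG], and evaluates it for every subspace.

**Theorem D (exact criterion).** *An affine subspace of positive dimension is of Groshev type if and only if*
$$\inf_{q\in\mathbb Z^d\setminus\{0\}}H(q)^{w_0}\|Rq\|>0. \tag{4}$$

**Theorem E (Groshev type is not inherited).** *There exist a plane $\mathcal L\subset K^3$ of Groshev type, an arc of a parabola $\mathcal M$ that is $2$-nondegenerate in $\mathcal L$, and a function $\psi$ with $S(\psi)<\infty$, such that every point of $\mathcal M$ is $\psi$-approximable.*

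Theorems B and D give the two criteria requested in [BBKM, Problem 5]. Theorem E answers Kleinbock's question negatively. It also shows that Theorem A(ii) becomes false if $(\log H(q))^\tau$ in (3) is replaced by a constant, because $S(\psi)<\infty$ forces $\psi^*(h)=o(h^{-w_0})$. We do not claim that our values of $\tau$ are optimal.

We claim no novelty for the real case of Corollary C(i). To our knowledge, Theorems A, B, D and E are new over both fields.

## 2. A counting lemma

For a $\nu\times d$ matrix $L=(I_\nu\ \,*)$ over $K$ and for $r,Q>0$, put
$$N_L(r,Q)=\#\{q\in\mathbb Z^d:\ H(q)\le Q,\ \|Lq\|\le rQ^\sigma\}.$$

**Lemma 1.** *The following hold with constants independent of $L,r,Q,Q'$.*

(a) *For $C\ge1$, we have $N_L(Cr,CQ)\ll_C N_L(r,Q)$.*

(b) *For $Q\ge Q'>0$, we have $N_L(r,Q)\ll r^\nu Q^d+(Q/Q')^{d-1}N_L(r,Q')$.*

*Proof.* (a) Split $[-CQ,CQ]^d$ into $O_C(1)$ sets of diameter at most $Q$. Split the ball of radius $Cr(CQ)^\sigma$ in $K^\nu$ into $O_C(1)$ sets of diameter at most $rQ^\sigma$. If $(q,Lq)$ and $(q',Lq')$ lie in the same product of pieces, then $q-q'$ is counted by $N_L(r,Q)$.

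(b) We have $N_L(r,Q)=\#(\Gamma\cap Q\mathcal C)$ for a lattice $\Gamma$ and a symmetric convex body $\mathcal C$ that do not depend on $Q$:

- over $\mathbb R$, take $\Gamma=\mathbb Z^d$ and $\mathcal C=\{v\in[-1,1]^d:\|Lv\|\le r\}$;
- over $\mathbb Q_p$, take $\Gamma=\{q\in\mathbb Z^d:\|Lq\|\le r\}$ and $\mathcal C=[-1,1]^d$.

In both cases the identity block of $L$ gives $\operatorname{vol}\mathcal C/\det\Gamma\ll r^\nu$. Let $\lambda_1\le\dots\le\lambda_d$ be the successive minima. We use the standard estimate
$$\#(\Gamma\cap Q\mathcal C)\asymp_d\prod_{i=1}^d(1+Q/\lambda_i).$$
For the upper bound see [He]. For the lower bound, take integer combinations of independent vectors realizing the minima.

If $\lambda_d\le Q$, the product is $\ll r^\nu Q^d$ by Minkowski's second theorem. Otherwise its last factor is at most $2$, and each other factor is at most $(Q/Q')(1+Q'/\lambda_i)$. ∎

## 3. Proof of Theorem B

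On a degenerate curve, the zeros of the functions $q\cdot\tilde f$ may cluster heavily. We attach to each cluster a ball whose size is proportional to its multiplicity. The pigeonhole principle shows that these balls consist of well approximated points, and Lemma 1(b) gives quasi-independence between different heights. A clustering multiplicity also appears, in a different role, in the work of Kim and Neckrasov [KN] on twisted approximation.

### 3.1 Normalization

By Fubini's theorem we may assume $m=1$. The curve is then $f(x)=(x,f_2(x),\dots,f_n(x))$.

The assertion, taken for all $\psi$ at once, is invariant under invertible affine maps with rational coefficients. Indeed, clearing denominators replaces $\psi(h)$ by $C^{-1}\psi(Ch)$, which preserves divergence. After localizing and rescaling, we may therefore assume that $x$ ranges over $\mathcal O=\mathbb Z_p$ or $\mathcal O=[0,1)$, and that
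$$\sum_{i\ge2}\sup|f_i|\le\tfrac1{100},\qquad \sum_{i\ge2}\operatorname{Lip}(f_i)\le\tfrac1{100}.$$
Extend $f_2,\dots,f_n$ to $K$ by composing with a $1$-Lipschitz retraction onto $\overline{\mathcal O}$.

Write $F_q=q\cdot\tilde f$. Then
$$|F_q(x)-F_q(y)-q_1(x-y)|\le\tfrac1{100}H(q)^\sigma|x-y|. \tag{5}$$
In particular, $F_q$ is $2H(q)^\sigma$-Lipschitz. In the rest of this section, implied constants depend only on $K$ and $n$.

Put
$$Q_t=2^t,\qquad \epsilon_t=\min\{1,Q_t^{w_0}\psi(2Q_t)\},\qquad \rho_t=\epsilon_tQ_t^{-d}.$$
Then $\sum\epsilon_t=\infty$. Define two sets of integer vectors,
$$\mathcal S_t=\{q: H(q)\le Q_t,\ |q_1|\ge Q_t^\sigma/2\}\ \subset\ \mathcal S_t'=\{q: H(q)\le 2Q_t,\ |q_1|\ge Q_t^\sigma/4\}.$$
For $q\in\mathcal S_t'$, (5) shows that $x\mapsto x-F_q(x)/q_1$ is a contraction of $K$. So $F_q$ has a unique zero $z(q)$, and by (5)
$$|x-z(q)|\le5Q_t^{-\sigma}|F_q(x)|. \tag{6}$$

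### 3.2 Heavy cells

A *cell* is a ball in $\mathbb Z_p$, or a half-open dyadic interval in $[0,1)$. Two cells are nested or disjoint. The measure $|J|$ of a cell equals its diameter. Fix a point $x_J\in J$, taking the midpoint in the real case, and put
$$N_t(J)=\#\{q\in\mathbb Z^d: H(q)\le Q_t,\ |F_q(x_J)|\le|J|Q_t^\sigma\}.$$
The Lipschitz bound and Lemma 1(a) give
$$\#\{q\in\mathcal S_t':|z(q)-x_J|\le16|J|\}\ll N_t(J),\qquad N_t(J)\ll N_t(J')\quad\text{if }J\subset J'. \tag{7}$$

Fix a cell $I$. From now on, all cells are contained in $I$, and $t$ is large in terms of $I$. We have
$$N_t(I)\ll|I|Q_t^d,\qquad \#\{q\in\mathcal S_t:z(q)\in I\}\gg|I|Q_t^d. \tag{8}$$
The first bound is Lemma 1(b) with $Q'=1/2$.

For the second, choose any integers $q_2,\dots,q_n\in[-Q_t,Q_t]$ and $q_1\in[Q_t/2,3Q_t/4]$, with $q_1$ prime to $p$ in the $p$-adic case. There are then $\gg|I|Q_t$ integers $q_0\in[-Q_t,Q_t]$ with $|F_q(x_I)|\le|I|Q_t^\sigma/20$. By (6), each resulting $q$ has $z(q)\in I$.

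Call a cell $J$ *$t$-heavy* if it contains $z(q)$ for some $q\in\mathcal S_t$ and
$$|J|\le\rho_tN_t(J).$$
Let $G_t$ be the union of the $t$-heavy cells. It is the disjoint union of finitely many maximal ones. Since $N_t(J)\ge1$, every $z(q)\in I$ with $q\in\mathcal S_t$ lies in $G_t$.

**Claim 1.** *If $x\in G_t$, there is $q\ne0$ with $H(q)\le2Q_t$ and $|F_q(x)|\ll\rho_tQ_t^\sigma$.*

Let $J\ni x$ be $t$-heavy. If $|J|\le\rho_t$, take $q\in\mathcal S_t$ with $z(q)\in J$. Otherwise $N_t(J)\ge2$. Each vector counted by $N_t(J)$ has $|F_q(x)|\le3|J|Q_t^\sigma$. So two of these vectors have values differing by $\ll|J|Q_t^\sigma/N_t(J)\le\rho_tQ_t^\sigma$. Take their difference.

**Claim 2.** *If a cell $J$ contains a maximal $t$-heavy cell, then $\rho_tN_t(J)\ll|J|$.*

If the containment is strict, then $J$ contains a zero $z(q)$ with $q\in\mathcal S_t$ but is not heavy. Hence $\rho_tN_t(J)<|J|$. If $J\ne I$ is itself maximal, apply this to its parent and use (7). If $J=I$, use (8) and $\epsilon_t\le1$.

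**Claim 3.** *For any cell $J_0$, the union of the $t$-heavy cells contained in $J_0$ has measure $\ll\rho_tN_t(J_0)$.*

Let $J$ be $t$-heavy, and choose $q^*\in\mathcal S_t$ with $z(q^*)\in J$. Let $J^+$ be the closed ball of radius $15|J|$ about $x_J$.

If $q$ is counted by $N_t(J)$, the triangle inequality shows that $q$ or $q+q^*$ lies in $\mathcal S_t'$. Call that vector $q'$. Then $|F_{q'}(x_J)|\le3|J|Q_t^\sigma$, so $z(q')\in J^+$ by (6). The map $q\mapsto q'$ is at most two-to-one. Hence
$$|J|\le\rho_tN_t(J)\le2\rho_t\,\#\{q'\in\mathcal S_t':z(q')\in J^+\}. \tag{9}$$

Now consider the finitely many cells that are maximal among the $t$-heavy cells in $J_0$. By Vitali's lemma, there is a subfamily whose balls $J^+$ are disjoint and whose tripled balls cover the union. Sum (9) over this subfamily and apply (7) to $J_0$. This proves the claim.

### 3.3 Quasi-independence

By (7) and Claim 2, a maximal $t$-heavy cell $J$ contains $z(q)$ for $\ll|J|/\rho_t$ vectors $q\in\mathcal S_t$. Summing over $J$ and using (8) gives $|G_t|\gg\epsilon_t|I|$. Claim 3 with $J_0=I$ and (8) give the reverse bound. Thus
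$$|G_t|\asymp\epsilon_t|I|. \tag{10}$$

Let $k<t$ both be large, let $J$ be a maximal $k$-heavy cell, and put
$$\theta=\epsilon_t+2^{k-t}\epsilon_t/\epsilon_k .$$
For every cell $J'\supset J$, Lemma 1(b) and Claim 2 give
$$\rho_tN_t(J')\ll\rho_t\Big(|J'|Q_t^d+2^{(t-k)(d-1)}\frac{|J'|}{\rho_k}\Big)=\theta|J'|. \tag{11}$$
We deduce that $|G_t\cap J|\ll\theta|J|$, in two cases.

- If some $J'\supset J$ is $t$-heavy, then (11) forces $\theta\gg1$, and the bound is trivial.
- Otherwise, every $t$-heavy cell meeting $J$ is contained in $J$. The bound follows from Claim 3 and from (11) with $J'=J$.

Summing over $J$ and using (10), we obtain
$$|G_k\cap G_t|\ll(\epsilon_k\epsilon_t+2^{k-t}\epsilon_t)|I|.$$
Let $E$ be the sum of $\epsilon_t$ over $t_0\le t\le t_1$, with $t_0$ large and fixed. Over this range,
$$\sum_t|G_t|\gg E|I|,\qquad \sum_{k,t}|G_k\cap G_t|\ll(E^2+E)|I|.$$
Since $E\to\infty$ as $t_1\to\infty$, the Kochen–Stone form of the Borel–Cantelli lemma gives
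$$|\limsup G_t|\ \ge\ \limsup_{t_1\to\infty}\frac{(\sum_t|G_t|)^2}{\sum_{k,t}|G_k\cap G_t|}\ \gg\ |I|.$$

Let $x\in\limsup G_t$. For infinitely many $t$, Claim 1 gives $q\neq0$ with $H(q)\le 2Q_t$ and
$$|F_q(x)|<C_0\min\{Q_t^{-w_0},\psi(2Q_t)\},$$
where $C_0$ depends only on $K$ and $n$. Either infinitely many distinct $q$ occur, or $F_q(x)=0$ for one of them and we can use its multiples. In both cases $f(x)$ is $C_0\psi$-approximable.

Apply this with $\psi/C_0$ in place of $\psi$. The set of $x$ for which $f(x)$ is $\psi$-approximable occupies at least a fixed positive proportion of every cell. By the density theorem it has full measure. ∎

## 4. Proof of Theorem A and Corollary C

### 4.1 Definitions and cited tools

We follow [KT, K2, DG]. Let $\mu$ be a Radon measure on a metric space with the Besicovitch covering property. All balls are centred in $\operatorname{supp}\mu$, and $\|F\|_B$ denotes $\sup_{B\cap\operatorname{supp}\mu}|F|$.

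- The measure is *Federer on $V$* if $\mu(3B)\ll\mu(B)$ whenever $3B\subset V$. It is *Federer* if almost every point has such a neighbourhood $V$.
- A function $F$ is *$(C,\alpha)$-good on $V$* if $\mu\{x\in B:|F(x)|<\varepsilon\}\le C(\varepsilon/\|F\|_B)^\alpha\mu(B)$ for all balls $B\subset V$ and all $\varepsilon>0$.
- The pair $(f,\mu)$ is *good* if almost every point has a neighbourhood on which, for some $C,\alpha>0$, all linear combinations of $1,f_1,\dots,f_n$ are $(C,\alpha)$-good. It is *$\alpha$-good* if the same $\alpha$ works almost everywhere.
- The pair is *nonplanar in $\mathcal L$* if $f(B\cap\operatorname{supp}\mu)$ affinely spans $\mathcal L$ for every ball $B$.

Again write $F_q=q\cdot\tilde f$. If $(f,\mu)$ is nonplanar in $\mathcal L$ and $f$ is bounded on $B$, then
$$\|F_q\|_B\gg_B\|Rq\|, \tag{12}$$
because both sides are seminorms in $q\in K^d$ with the same kernel.

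We use two known results.

**(G)** ([KM, Proposition 3.4], [KT, §4].) If a $C^l$ map of $m$ variables is $l$-nondegenerate at a point, then near that point all linear combinations of $1$ and its coordinates are $(C,1/(ml))$-good for Haar measure, for some $C$. Using affine coordinates on $\mathcal L$, the same holds for maps that are $l$-nondegenerate in $\mathcal L$.

**(ND)** (Quantitative nondivergence: [K2, Theorem 2.2] over $\mathbb R$, [DG, Theorem 5.3] over $\mathbb Q_p$.) Let $J$ be a ball with $\mu$ Federer on $3^dJ$. Let $g:3^dJ\to\mathrm{GL}_d(K)$ be continuous, and let $T>0$. For nonzero $\omega\in\bigwedge^j\mathbb Z^d$ put
$$c_\omega(x)=H(\omega)^{1-\sigma}\|g(x)\omega\|.$$
Suppose that, for $1\le j\le d$ and every primitive decomposable $\omega\in\bigwedge^j\mathbb Z^d$, the function $c_\omega$ is $(C,\alpha)$-good on $3^dJ$ and $\|c_\omega\|_J\ge T^j$. Then for every $Q>0$,
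$$\mu\{x\in J:\ c_q(x)\le Q\text{ for some }q\in\mathbb Z^d\setminus\{0\}\}\ll(Q/T)^\alpha\mu(J).$$
The constant depends only on $d,C,\alpha$ and the Besicovitch and Federer constants.

To obtain this form over $\mathbb Q_p$, apply the cited theorem to $((2T)^{-1}I_d,\,g(x))\in\mathrm{GL}_d(\mathbb R\times\mathbb Q_p)$. The primitive $\mathbb Z[1/p]$-module attached to $\omega$ is mapped to one of covolume $\asymp(2T)^{-j}c_\omega(x)$. The proof in [DG] uses the Federer property only on $3^dJ$.

### 4.2 A measure estimate

The next proposition replaces the conditions on all exterior powers by a condition on vectors. The reduction is in the spirit of the observation of Simmons and Shah–Yang mentioned in §1.2.

**Proposition 2.** *Suppose that, on $3^dJ$, the measure $\mu$ is Federer, $f$ is continuous with $\|f\|\le M$, and all linear combinations of $1,f_1,\dots,f_n$ are $(C,\alpha)$-good. Let $u=(0,1,u_2,\dots,u_n)\in K^d$ with $\|u\|\le M$. Let $\rho,D\in(0,1]$ and $Q,T\ge1$ satisfy $\rho DT^d\le1$ and*
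$$\|F_q\|_J\ge\rho H(q)^\sigma\big(T/H(q)\big)^n\quad\text{whenever }0<H(q)\le T. \tag{13}$$
*Then the set of $x\in J$ for which some $q\in\mathbb Z^d$ satisfies*
$$0<H(q)\le Q,\qquad|F_q(x)|\le\rho Q^\sigma,\qquad|q\cdot u|\le DQ^\sigma \tag{14}$$
*has measure $\ll(Q/T)^\alpha\mu(J)$. The constant depends only on $K$, $M$ and the data in (ND).*

*Proof.* Choose $\beta_0,\beta_1\in K$ with $|\beta_0|\asymp1/\rho$ and $|\beta_1|\asymp1/D$. Define
$$g(x)v=\big(\beta_0\,v\cdot\tilde f(x),\ \beta_1\,v\cdot u,\ v_2,\dots,v_n\big).$$
This matrix is triangular, and $\|g(x)^{-1}\|\ll1$. Condition (14) implies $c_q(x)\ll Q$.

Only the first row of $g(x)$ varies. So each coordinate of $g(x)\omega$ is a linear combination of $1,f_1,\dots,f_n$, and $c_\omega$ is $(C,\alpha)$-good. By (ND), applied with a constant multiple of $T$, it suffices to prove $\|c_\omega\|_J\gg T^j$.

For $j=d$ we have $c_\omega\asymp1/(\rho D)\ge T^d$.

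Let $j\le n$, and let $V\subset\mathbb Q^d$ be the subspace attached to $\omega$. The lattice $V\cap\mathbb Z^d$ has covolume $\asymp H(\omega)$. By Minkowski's theorem it contains some $q\ne0$ with $H(q)^j\ll H(\omega)$.

Consider the singular values of $g(x)$ restricted to $V\otimes K$. Over $\mathbb Q_p$, these are the absolute values of its elementary divisors. They are all $\gg1$, the largest is $\gg\|g(x)q\|/\|q\|$, and their product is $\asymp\|g(x)\omega\|/\|\omega\|$. Since $\omega$ is primitive, $\|\omega\|=H(\omega)^\sigma$. Therefore
$$c_\omega(x)=H(\omega)\frac{\|g(x)\omega\|}{\|\omega\|}\gg H(q)^j\max\Big\{1,\frac{|F_q(x)|}{\rho H(q)^\sigma}\Big\}.$$
If $H(q)>T$, we are done. Otherwise (13) gives $\|c_\omega\|_J\gg H(q)^j(T/H(q))^n\ge T^j$. ∎

Given $a>0$, we use the following parameters for large integers $t$:
$$Q=2^t,\qquad T=Qt^a,\qquad \rho=\psi^*(Q/2)Q^{-\sigma}.$$
The function $\epsilon(h)=h^{w_0}\psi^*(h)$ is non-increasing, and $\rho=2^{w_0}\epsilon(Q/2)Q^{-d}$.

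**Lemma 3.** *Let $\mathcal L$ be $(\psi,\tau)$-Diophantine. Let $b\ge0$ and $c>0$, and suppose $\tau w_0>da+b$. Then for all large $t$,*
$$c\,t^{-b}\|Rq\|\ge\rho H(q)^\sigma\big(T/H(q)\big)^n\quad\text{whenever }0<H(q)\le T.$$

*Proof.* Write $H=H(q)$. The required inequality is
$$H^{w_0-1}\|Rq\|\ge c^{-1}2^{w_0}\epsilon(Q/2)\,t^{na+b}/Q. \tag{15}$$
Applying (3) to the multiples of $q$ shows that $Rq\ne0$. The right side of (15) tends to $0$. So, for any fixed $H_0$, (15) holds for all $H\le H_0$ once $t$ is large.

Take $H_0$ large, and let $H_0<H\le T$. Since $\tau>a$, for large $t$ we have
$$H/(\log H)^\tau\le T/(\log T)^\tau\le Q/2 .$$
By (3) and the monotonicity of $\epsilon$,
$$H^{w_0-1}\|Rq\|\gg\epsilon(Q/2)\frac{(\log H)^{\tau w_0}}{H}\ge\epsilon(Q/2)\frac{(\log T)^{\tau w_0}}{T}\gg\epsilon(Q/2)\frac{t^{\tau w_0-a}}{Q}.$$
As $\tau w_0-a>na+b$, this gives (15) for large $t$. ∎

Let $E_t$ be the set of $x$ such that $|F_q(x)|\le\psi(Q/2)$ for some $q$ with $0<H(q)\le Q$. If $f(x)$ is $\psi$-approximable, then $x\in E_t$ for infinitely many $t$. By the Borel–Cantelli lemma, Theorem A follows once we show that $\sum_t\mu(E_t\cap B)<\infty$ for a small ball $B$ about almost every point.

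### 4.3 Proof of Theorem A(i)

Choose $a$ with $1/\alpha<a<\tau w_0/d$. We apply Proposition 2 with $J=B$, $u=(0,1,0,\dots,0)$ and $D=1$. The last condition in (14) is then automatic.

The bound on $\psi$ gives $\epsilon(Q/2)\ll t^{-\tau w_0}$, so $\rho T^d\ll t^{da-\tau w_0}\to0$. Condition (13) follows from (12) and Lemma 3 with $b=0$. Hence $\mu(E_t\cap B)\ll t^{-a\alpha}$, which is summable. ∎

### 4.4 Proof of Theorem A(ii)

We separate large and small derivatives, as in [BKM].

Parametrize $\mathcal M$ locally as a graph $f$, and let $\mu$ be Haar measure on $K^m$. Permuting coordinates only permutes the columns of $R$, so we may assume $f_1(x)=x_1$. Around a point of nondegeneracy, choose concentric sup-norm balls $B$ and $B'=2B$ such that (G) holds on $B'$ with $\alpha=1/(ml)$.

Write $F_q'=\partial_1F_q$. Since $f$ is $C^2$, after shrinking the balls there is $M\ge1$ such that, on $B'$ and for $H(q)\le Q$,
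$$\begin{gathered}|F_q'(x)|\le MQ^\sigma,\qquad |F_q'(x)-F_q'(y)|\le MQ^\sigma\|x-y\|,\\ |F_q(x+he_1)-F_q(x)-hF_q'(x)|\le MQ^\sigma|h|^2.\end{gathered} \tag{16}$$

Put
$$a=ml+1,\qquad b=dam^2l,\qquad D_0=t^{-da},\qquad \rho'=\psi(Q/2)Q^{-\sigma}\le\rho .$$
Since $d\le2w_0$ and $l\ge2$,
$$da+b=d(ml+1)(m^2l+1)\le\tfrac92w_0m^3l^2<\tau w_0 .$$
Since $S(\psi)<\infty$, we have $\epsilon(h)\to0$. For large $t$ we also have $\rho'\le1/Q\le D_0^2$.

**Small derivative.** Consider the points $x\in E_t\cap B$ having a witness $q$ with $|F_q'(x)|\le D_0Q^\sigma$. Cover $B$ by $O(D_0^{-m})$ balls $J$ of radius $D_0$, with centres $x_J\in B$. For large $t$, each $3^dJ$ lies in $B'$.

On $J$, use the constant vector $u=\partial_1\tilde f(x_J)$. By (16), the points under consideration satisfy (14) with $D=(M+1)D_0$. Also $\rho DT^d\ll\epsilon(Q/2)\to0$.

Goodness on $B'$ gives $\mu(J)\ll(\|F_q\|_J/\|F_q\|_{B'})^\alpha$. Together with (12), this yields, uniformly in $J$ and $q$,
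$$\|F_q\|_J\gg D_0^{m/\alpha}\|Rq\|=t^{-b}\|Rq\|.$$
So Lemma 3 gives (13). Applying Proposition 2 and summing over $J$, we find that these points have total measure $\ll t^{-a\alpha}$. This is summable because $a\alpha>1$.

**Large derivative.** Fix $x_2,\dots,x_m$ and vary $x_1$. For each $\delta=2^iD_0\le M$ with $i\ge0$, consider the system
$$|F_q(x)|\le\rho'Q^\sigma,\qquad\delta Q^\sigma<|F_q'(x)|\le2\delta Q^\sigma,\qquad H(q)\le Q. \tag{17}$$
Split the range of $x_1$ into $O(1/\delta)$ sets $I$ of diameter at most $\delta/(2M)$, and fix a point $x_I$ in each.

If (17) has a solution in $I$, then (16) gives $|F_q'(x_I)|\ll\delta Q^\sigma$ and $|F_q(x_I)|\ll\delta^2Q^\sigma$. Given $q_2,\dots,q_n$, the first inequality leaves $O(1+\delta Q)$ choices of $q_1$. The second then leaves $O(1+\delta^2Q)$ choices of $q_0$. Since $\delta^2Q\ge1$, there are $O(\delta^3Q^d)$ possible vectors $q$.

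For each such $q$, any two solutions $x,y\in I$ satisfy, by (16),
$$2\rho'Q^\sigma\ge|F_q(x)-F_q(y)|\ge\tfrac12\delta Q^\sigma|x_1-y_1|.$$
So its solutions in $I$ have measure $O(\rho'/\delta)$. The total for this $\delta$ is
$$\ll\delta^{-1}\cdot\delta^3Q^d\cdot\rho'/\delta=\delta\rho'Q^d .$$
Summing over $\delta$ and integrating over $x_2,\dots,x_m$ gives $O(Q^{w_0}\psi(Q/2))$. This is summable in $t$ because $S(\psi)<\infty$. ∎

### 4.5 Proof of Corollary C

(i) Dirichlet's theorem and (1) give $w(y)\ge\max(w_0,w(A))$ for every $y\in\mathcal L$. If $v>\max(w_0,w(A))$, then $\psi(h)=h^{-v}$ satisfies (3) and the decay condition of Theorem A(i) for every $\tau$. Apply that theorem locally, choosing $\tau$ according to the local value of $\alpha$. We obtain $w(f(x))\le v$ almost everywhere, and we let $v$ decrease to $\max(w_0,w(A))$.

(ii) If $S(\psi)<\infty$, then $\psi^*(h)\ll h^{-w_0}$, so (3) holds and Theorem A(ii) applies. The divergence half is Theorem B. ∎

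## 5. Proof of Theorem D

By Theorem B, only the convergence half is at issue.

**Sufficiency.** Suppose $\|Rq\|\ge cH(q)^{-w_0}$ for all $q\ne0$. If $0<H(q)\le Q$, then
$$cQ^{-d}\le\|Rq\|Q^{-\sigma}\ll1.$$
Given $r\ge cQ^{-d}$, put $Q'=(c/(2r))^{1/d}\le Q$. Every nonzero $q$ of height at most $Q'$ has $\|Rq\|\ge2r(Q')^\sigma$. So $N_R(r,Q')=1$, and Lemma 1(b) gives
$$N_R(r,Q)\ll r^{s+1}Q^d+(rQ^d)^{1-1/d}.$$
Sum over dyadic $r$ with $cQ^{-d}\le r\ll1$. Since $s\ge1$,
$$\sum_{0<H(q)\le Q}\frac1{\|Rq\|}\ll\sum_r\frac{N_R(r,Q)}{rQ^\sigma}\ll Q^{w_0}\sum_r\big(r^s+(rQ^d)^{-1/d}\big)\ll Q^{w_0}. \tag{18}$$

Let $B\subset K^s$ be a ball and let $v=(v_0,\dots,v_s)\ne0$. Then $\{x\in B:|\tilde x\cdot v|<\eta\}$ has measure $\ll_B\eta/\|v\|$. Indeed, if $\max_{i\ge1}|v_i|\gg_B\|v\|$, this follows from Fubini's theorem. Otherwise $|\tilde x\cdot v|\ge\|v\|/2$ on $B$, so the set is empty unless $\eta>\|v\|/2$.

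By (18), the measures of the sets $\{x\in B:|\tilde x\cdot Rq|<\psi(H(q))\}$ therefore have sum
$$\ll\sum_{q\ne0}\frac{\psi(H(q))}{\|Rq\|}\ll\sum_{t\ge0}2^{tw_0}\psi(2^t).$$
This is finite when $S(\psi)<\infty$, and the Borel–Cantelli lemma applies.

**Necessity.** For any sequence of positive integers $H_j\to\infty$, the function
$$\psi(h)=\sum_{j:\,H_j\ge h}j^{-3/2}H_j^{-w_0} \tag{19}$$
is an approximating function with $S(\psi)\le\sum j^{-3/2}<\infty$.

If (4) fails, choose $q^{(j)}$ with heights $H_j\to\infty$ and $\|Rq^{(j)}\|\le j^{-2}H_j^{-w_0}$. (If $Rq=0$ for some $q\ne0$, use its multiples.) Then (1) holds for the function (19), so every point of $\mathcal L$ is $\psi$-approximable. ∎

## 6. Proof of Theorem E

Here $n=3$ and $w_0=4-\sigma$. Over $\mathbb Q_p$, put $\pi=p$ and $U=\mathbb Z_p$. Over $\mathbb R$, put $\pi=1/2$ and $U=(0,1)$. Let $X_k=|\pi|^{-4^k}$, so that $X_{k+1}=X_k^4$.

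For $j\ge1$, put $z_{2j}=0$ and
$$z_{2j+1}=\begin{cases}j,&K=\mathbb Q_p,\\ 2^{-i}j-1,\ \text{ where }2^i\le j<2^{i+1},&K=\mathbb R.\end{cases}$$
Every $x\in U$ satisfies
$$|x-z_{2j+1}|\le2/j\quad\text{for infinitely many }j. \tag{20}$$
Indeed, each range $[p^i,2p^i)$, respectively $[2^i,2^{i+1})$, contains such a $j$.

Define
$$P(x)=\sum_{k\ge2}\pi^{4^k}(x-z_k)^2=a_0+a_1x+a_2x^2,$$
$$\mathcal L=\{y:y_3=a_0+a_1y_1+a_2y_2\},\qquad\mathcal M=\{(x,x^2,P(x)):x\in U\}.$$
The curve $\mathcal M$ is $2$-nondegenerate in $\mathcal L$ at every point.

**The plane is of Groshev type.** We have $Rq=(q_i+a_iq_3)_{i=0,1,2}$ and $a_2=\sum_{k\ge2}\pi^{4^k}$. If $q\neq0$ and $q_2=q_3=0$, then $\|Rq\|\ge1/H(q)$. By Theorem D, it therefore suffices to prove
$$|\ell(v)|\gg H^{-w_0}\quad\text{for } v=(q_2,q_3)\ne0, \tag{21}$$
where $\ell(v)=q_2+a_2q_3$ and $H=H(v)$.

The vectors $v_k=X_k^\sigma\big(-\sum_{i=2}^k\pi^{4^i},\,1\big)$ are primitive integer vectors, with $H(v_k)\asymp X_k$ and $|\ell(v_k)|\asymp X_k^{\sigma-4}$. For large $H$, let $k$ be least with $H\le X_k^2$. Then $X_k<H^2$.

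If $v$ is a multiple of $v_k$, then $|\ell(v)|\gg(X_k/H)X_k^{-w_0}\gg H^{-w_0}$.

Otherwise $\Delta=X_k^\sigma\ell(v)-q_3\ell(v_k)=\det(v,v_k)$ is a nonzero integer of ordinary size $O(HX_k)$. Hence $|\Delta|\gg(HX_k)^{\sigma-1}$. On the other hand,
$$|q_3\ell(v_k)|\ll H^\sigma X_k^{\sigma-4}\le X_k^{-1}(HX_k)^{\sigma-1}.$$
For large $H$ it follows that $|\ell(v)|\gg H^{\sigma-1}X_k^{-1}\ge H^{\sigma-3}\ge H^{-w_0}$.

This proves (21) for large $H$. Taking multiples shows that $\ell(v)\ne0$ for the finitely many remaining $v$, so (21) holds in general.

**The parabola is not.** Let $k=2j$, and let $P_k$ be the partial sum of $P$ up to index $k$. Since $z_k=0$, the polynomial $X_k^\sigma P_k$ has integer coefficients of ordinary size $O(X_k)$. So there are distinct vectors $q^{(j)}\in\mathbb Z^4$, of heights $H_j\ll X_k$, such that
$$q^{(j)}\cdot(1,x,x^2,P(x))=X_k^\sigma\big(P(x)-P_k(x)\big).$$
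For $x\in U$, the absolute value of this expression is
$$\ll X_k^\sigma\big(X_k^{-4}|x-z_{2j+1}|^2+X_k^{-16}\big).$$
By (20), it is $\ll j^{-2}H_j^{-w_0}$ for infinitely many $j$. Hence every point of $\mathcal M$ is $\psi$-approximable for the function (19), although $S(\psi)<\infty$. ∎

## References

[Be] V. Beresnevich, *A Groshev type theorem for convergence on manifolds*, Acta Math. Hungar. 94 (2002).

[BBKM] V. Beresnevich, V. Bernik, D. Kleinbock, G. Margulis, *Metric Diophantine approximation: the Khintchine–Groshev theorem for non-degenerate manifolds*, Mosc. Math. J. 2 (2002), 203–225.

[BGGV] V. Beresnevich, A. Ganguly, A. Ghosh, S. Velani, *Inhomogeneous dual Diophantine approximation on affine subspaces*, IMRN (2020); arXiv:1711.08559.

[BKM] V. Bernik, D. Kleinbock, G. Margulis, *Khintchine-type theorems on manifolds: the convergence case for standard and multiplicative versions*, IMRN (2001).

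[DG] S. Datta, A. Ghosh, *Diophantine inheritance for p-adic measures*, arXiv:1903.09362.

[G1] A. Ghosh, *Diophantine approximation and the Khintchine–Groshev theorem*, Monatsh. Math. 163 (2011), 281–299.

[G2] A. Ghosh, *Diophantine approximation on subspaces of $\mathbb R^n$ and dynamics on homogeneous spaces*, Handbook of Group Actions IV; arXiv:1606.02399.

[He] M. Henk, *Successive minima and lattice points*, Rend. Circ. Mat. Palermo (2) Suppl. 70 (2002).

[Hu] J.-J. Huang, *Extremal affine subspaces and Khintchine–Jarník type theorems*, Geom. Funct. Anal. 34 (2024), 113–163.

[K1] D. Kleinbock, *Extremal subspaces and their submanifolds*, Geom. Funct. Anal. 13 (2003), 437–466.

[K2] D. Kleinbock, *An extension of quantitative nondivergence and applications to Diophantine exponents*, Trans. Amer. Math. Soc. 360 (2008), 6497–6523.

[KM] D. Kleinbock, G. Margulis, *Flows on homogeneous spaces and Diophantine approximation on manifolds*, Ann. of Math. 148 (1998), 339–360.

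[KN] T. Kim, V. Neckrasov, *Twisted Diophantine approximation I: asymptotic theory*, arXiv:2609.36411.

[KT] D. Kleinbock, G. Tomanov, *Flows on S-arithmetic homogeneous spaces and applications to metric Diophantine approximation*, Comment. Math. Helv. 82 (2007), 519–581.

[MS] A. Mohammadi, A. Salehi Golsefidy, *Simultaneous Diophantine approximation in non-degenerate p-adic manifolds*, Israel J. Math. 188 (2012); arXiv:1109.6428.

[SY] N. Shah, P. Yang, *Equidistribution of expanding degenerate manifolds in the space of lattices*, Proc. Lond. Math. Soc. (2024).
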